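\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{notation*}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cl}{\operatorname{Cl}}
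\newcommand{\step}[1]{\vspace{0.25cm}\noindent{\em #1}}

\title{Siegel disks whose boundary is the whole Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every irrational number $\alpha$, we construct a transcendental meromorphic function with an invariant Siegel disk of rotation number $\alpha$ whose boundary is the whole Julia set. In particular, repelling periodic points are dense in the boundary of this Siegel disk. This settles, for transcendental meromorphic maps, the question of whether the boundary of a Siegel disk can contain a periodic point. As applications, we show that these Julia sets are indecomposable continua, and that the boundary map is nevertheless an irrational rotation from the point of view of harmonic measure.
\end{abstract}

\section{Introduction}

A holomorphic map $f$ divides its phase space into the Fatou set, where the iterates are equicontinuous, and the Julia set $\J(f)$, where repelling periodic points are dense. The two meet along the boundaries of the Fatou components, and much of what is known about Julia sets has been learned by approaching them from the stable side. If $U$ is a simply connected invariant Fatou component, a Riemann map turns $f|_U$ into an inner function, and one hopes that the induced map of the circle is a good model for $f|_{\partial U}$. Periodic points are the most basic test of this hope.

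For basins, the model is expanding and the test is passed in many cases. Przytycki and Zdunik \cite{PZ94} proved that periodic points are dense in the boundary of every attracting or parabolic basin of a rational map. The corresponding question for a periodic Fatou component of a transcendental map is posed by Jov\'e in \cite{Jov24a}. Positive answers for basins and certain Baker domains, under conditions on the singular values, are given in \cite{JF23, Jov24a, Jov24b}. The last of these works develops Pesin theory for harmonic measure, and obtains periodic boundary points from a positive Lyapunov exponent.

Siegel disks are the other simply connected Fatou components with an invariant harmonic measure. Here the model is an irrational rotation, which has no expansion and no periodic points, and one expects the boundary to have no periodic points either. Milnor \cite{Mil92} asked whether a Siegel disk of a rational map can have a periodic point on its boundary. The question makes equal sense for transcendental maps.

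The known results support the expectation. There are no periodic boundary points if the Siegel disk is a Jordan domain. For rotation numbers of bounded type, this covers all rational maps \cite{Zha11} and several families of entire functions (see \cite{Zak10, YZZ26} and references therein). P\'erez-Marco \cite{PM97} excluded periodic boundary points whenever $f$ is univalent on a simply connected neighbourhood of the closed Siegel disk, although such a boundary can be as wild as a pseudo-circle \cite{Che11}. For polynomials, Rogers \cite{Rog92} showed that a Siegel boundary containing a periodic point would have to be an indecomposable continuum. For area-preserving homeomorphisms of the sphere, an irrational prime end rotation number rules out periodic boundary points, apart from one exceptional configuration \cite{KLN15}. We know of no earlier example, rational or transcendental, of a Siegel disk with even one periodic point on its boundary.

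We show that, for transcendental maps, the expectation fails as completely as it can: the boundary of a Siegel disk may contain \emph{all} the repelling periodic points.

\subsection*{Statement of results}

For a transcendental meromorphic function $f\colon\C\to\Ch$, we regard $\J(f)$ as a compact subset of $\Ch$ containing $\infty$. All boundaries are taken in $\Ch$.

\begin{maintheorem}\label{teo:A}{\bf (A Siegel boundary can be the whole Julia set)}
For every irrational $\alpha\in(0,1)$, there exists a transcendental meromorphic function $f\colon\C\to\Ch$ with an invariant Siegel disk $U$ of rotation number $\alpha$ such that
\[\partial U=\J(f).\]
\end{maintheorem}

The theorem includes rotation numbers of bounded type, for which the Siegel disks of rational maps are quasidisks \cite{Zha11}. We give two applications, in which $f$ and $U$ are as in Theorem \ref{teo:A}.

\subsubsection*{Application. Topology of the Julia set}

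A continuum is \emph{indecomposable} if it is not the union of two proper subcontinua. Whether a Julia set can have this property has been studied for polynomials by Mayer and Rogers \cite{MR93}.

\begin{maincor}\label{corol:B}{\bf (Indecomposable Julia sets)}
The impression of every prime end of $U$ equals $\J(f)$, and $\J(f)$ is an indecomposable continuum.
\end{maincor}

\subsubsection*{Application. Periodic boundary points and harmonic measure}

Let $\omega_U$ be the harmonic measure on $\partial U$ based at the fixed point. In our examples the topological and the measurable dynamics on $\partial U$ are entirely different.

\begin{maincor}\label{corol:C}{\bf (Dense periodic points without expansion)}
Repelling periodic points are dense in $\partial U$, but none of them is accessible from $U$. The invariant measure $\omega_U$ has support $\J(f)$, and $(\partial U,\omega_U,f)$ is measurably isomorphic to the rotation by $\alpha$.
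\end{maincor}

\subsubsection*{Idea of the construction}

We start from the rigid rotation and alternate two operations on functions which are meromorphic outside a small disk, the \emph{hole}. The holes shrink to the essential singularity.

The first operation makes the rotation domain grow a thin tooth, which winds around a prescribed component of its own preimage. In the limit, this makes $\partial U$ backward invariant, and hence equal to the Julia set. The forward images of the tooth must be added as well. They are packed along disjoint spirals, and are shortened when their tips pass through the hole.

The second operation shrinks the hole by rational approximation. This creates new preimages of the rotation domain, which could be out of reach of later teeth, or could disconnect the Julia set. We control the approximant so that all preimage components are simply connected. Then we let the rotation domain absorb a suitable set of critical values, which brings every preimage component back to the hole.

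Building wild Siegel disks by repeated use of Runge's theorem is an idea used for locally defined univalent maps by P\'erez-Marco and Ch\'eritat (see \cite{Che11}). Our teeth are thickened by a quasiconformal version of the exposing of boundary points of Forstneri\v{c} and Wold \cite{FW09}, and holomorphy is restored by surgery, as in \cite{Shi87}. For other versions of Runge's theorem with control of the critical values, see \cite{BL24}.

\begin{remark*}
Approximation on compact sets with disconnected complement is essential to the proof. We do not know whether Theorem \ref{teo:A} holds with $f$ entire.
\end{remark*}

\begin{notation*}
We fix $\alpha$ and write $\lambda\coloneqq e^{2\pi i\alpha}$. Distances and uniform convergence refer to the spherical metric, and closeness of compact sets to the Hausdorff distance. Meromorphic and quasiregular maps are non-constant on each component of their domain. The orbit of a point under a partially defined map stops when it leaves the domain.
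\end{notation*}

\vspace{0.2cm}
{\bf Structure of the paper.} Section \ref{sect-prelim} collects the analytic tools, and Section \ref{sect-setting} describes the finite stages of the construction. In Section \ref{sect-A} we state the two operations and deduce Theorem \ref{teo:A}. Both rest on the thickening procedure of Section \ref{sect-combs}, and they are carried out in Sections \ref{sect-reach} and \ref{sect-shrink}. Section \ref{sect-appl} contains the proofs of the corollaries.

\section{Preliminaries}\label{sect-prelim}

\subsection{Iteration of meromorphic functions}

We use the following standard facts about a transcendental meromorphic function $f$ (see \cite{Ber93}). The Julia set is perfect and completely invariant, and repelling periodic points are dense in it. The backward orbit of every point, with at most two exceptions, accumulates everywhere on $\J(f)$. If $V$ is an open set meeting $\J(f)$ and $k\geq1$, the images of $V$ under the iterates of $f^k$, where defined, cover the sphere except for at most two points (the \emph{blow-up property}).

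\subsection{Quasiconformal surgery}

The next lemma is an instance of the usual surgery principle \cite{Shi87}.

\begin{lemma}{\bf (Straightening)}\label{lemma-straight}
Let $\Omega\subset\Ch$ be open, and let $F\colon\Omega\to\Ch$ be smooth and $k$-quasiregular. Let $h\colon D(0,r)\to W\subset\Omega$ be a $k$-quasiconformal homeomorphism with $F(h(z))=h(\lambda z)$. Assume that every orbit contains at most two points of $\Omega\smallsetminus W$ at which $\bar\partial F\neq0$, counted with repetition. Then there is a $k^3$-quasiconformal map $\psi\colon\Ch\to\Ch$, fixing $0$, $1$ and $\infty$, such that $\psi\circ F\circ\psi^{-1}$ is meromorphic on $\psi(\Omega)$ and $\psi\circ h$ is conformal.
\end{lemma}

\begin{proof}
Let $\mu$ be the Beltrami coefficient of $h^{-1}$ on $W$, and let $\mu=0$ outside $\Omega$. If the orbit of $z$ enters $W$ or leaves $\Omega$, define $\mu(z)$ by pulling back along the orbit. Otherwise, the Beltrami coefficient of $F^n$ at $z$ is eventually independent of $n$, and we take this value as $\mu(z)$. Then $F^*\mu=\mu$ almost everywhere on $\Omega$, and the dilatation of $\mu$ is at most $k^3$. The Measurable Riemann Mapping Theorem gives $\psi$.
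\end{proof}

By compactness of normalized quasiconformal maps, $\psi$ tends uniformly to the identity as $k\to1$.

\subsection{Rational approximation}

\begin{thm}{\bf (Runge)}\label{thm-runge}
Let $g$ be meromorphic near a compact set $Z\subsetneq\Ch$, and choose a point in each component of $\Ch\smallsetminus Z$. For every $\varepsilon>0$, there is a rational function $u$ such that $u-g$ is holomorphic near $Z$, $|u-g|<\varepsilon$ on $Z$, and the poles of $u$ outside $Z$ are among the chosen points.
\end{thm}

\begin{thm}{\bf (Hilbert's lemniscate theorem)}\label{thm-hilbert}
Let $C\subset\C$ be a continuum with connected complement, and let $N$ be a neighbourhood of $C$. There is a non-constant polynomial $Q$ with $|Q|<1$ on $C$ and $|Q|>1$ outside $N$, all of whose finite critical points lie in $\{|Q|<1\}$.
\end{thm}

See \cite[Sect. 5.5]{Ran95}. One takes a multiple of a Fekete polynomial. Its zeros lie in $C$, so $\{|Q|<1\}$ is connected, and the last assertion follows from the Riemann--Hurwitz formula.

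\subsection{Almost conformal maps near arcs}

We call a smooth map \emph{conformal along} a set if its derivative is complex linear and non-zero at each point of the set where the map is defined.

\begin{lemma}{\bf (Extension from an arc)}\label{lemma-arc}
Let $\gamma$ be a smooth compact arc, and let $\Theta\colon\gamma\to\Ch$ be a smooth embedding. Suppose that an extension of $\Theta$, conformal along $\gamma$, is given near a compact subset $C\subset\gamma$. Then $\Theta$ extends to a smooth embedding of a neighbourhood of $\gamma$, which is conformal along $\gamma$ and agrees with the given extension near $C$.
\end{lemma}

\begin{proof}
Choose coordinates in which $\gamma$ and $\beta\coloneqq\Theta\circ\gamma$ lie in $\C$. The map
\[\gamma(t)+is\gamma'(t)\longmapsto\beta(t)+is\beta'(t)\]
is conformal along $\gamma$. At points of $\gamma$ near $C$, it has the same value and derivative as the given extension. Patch the two with a cut-off function. The result is injective on $\gamma$ and a local diffeomorphism there, so it is injective near $\gamma$.
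\end{proof}

The following map pulls a tiny half-disk out into a long thin tooth.

\begin{lemma}{\bf (Stretching)}\label{lemma-stretch}
For all small $\delta>0$, there exist $\eta>0$ and a smooth embedding $E_\delta\colon\{\re w<\eta\}\to\C$, commuting with complex conjugation, such that
\begin{enumerate}[label={\em (\alph*)}]
\item $\re E_\delta(w)\geq\re w$ for all $w$, and $E_\delta(w)=w$ if $|w|\geq\delta$;
\item $E_\delta(w)$ lies within Euclidean distance $2\delta$ of $[0,1]$ if $|w|<\delta$, and $1-\delta<E_\delta(0)<1$;
\item as $\delta\to0$, we have $\eta\to0$ and the dilatation of $E_\delta$ tends to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa\colon[0,\infty)\to[0,1]$ be sm, with $\kappa=1$ on $[0,\frac12]$ and $\kappa=0$ on $[1,\infty)$. Put $\eta\coloneqq e^{-1/\delta^2}$ and
\[E_\delta(w)\coloneqq w-\delta^2\,\kappa(|w|/\delta)\log(2\eta-w).\]
For $|w|<\delta$ we have $\eta<|2\eta-w|<1$. So $E_\delta(w)-w$ has real part in $[0,1]$ and imaginary part of modulus at most $\pi\delta^2/2$. Also $E_\delta(0)=1-\delta^2\log2$. This gives (a) and (b).

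For $|w|<\delta/2$, the map is holomorphic and $\re E_\delta'=1+\delta^2\re(2\eta-w)^{-1}>1$. Elsewhere, its derivative differs from the identity by $O(\delta\log\delta^{-1})$. This gives (c). It also gives $\re\partial E_\delta>|\bar\partial E_\delta|$ everywhere, which implies injectivity on a convex domain.
\end{proof}

\section{On the setting}\label{sect-setting}

A \emph{rotation disk} for a map $f$ is a set $K=\varphi(\overline\D)\subset\Ch$, where $\varphi$ is univalent near $\overline\D$, $\varphi(0)=0$ and $f(\varphi(z))=\varphi(\lambda z)$. For $\rho>1$ close to $1$, we write $K_\rho\coloneqq\varphi(\overline{D(0,\rho)})$. The point $\varphi(re^{2\pi i\theta})$ has \emph{radius} $r$ and \emph{angle} $\theta\in\R/\Z$. A \emph{radial segment} is an arc on which the angle is constant.

\begin{defi}{\bf (Models)}\label{def-model}
A \emph{model} $(f,\Delta,\varphi)$ consists of a round open disk $\Delta\Subset\C\smallsetminus\{0\}$, called the \emph{hole}, a function $f$ meromorphic on an open set $\Omega\supset X\coloneqq\Ch\smallsetminus\Delta$, and a rotation disk $K=\varphi(\overline\D)\subset\Omega$, such that
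\begin{enumerate}[label={(M\arabic*)}]
\item $\partial K$ meets $\Delta$;
\item $f^{-1}(K)$ is a finite union of disjoint closed Jordan domains in $\Omega$, called \emph{sheets}, with no critical point on their boundaries;
\item every sheet meets $\Delta$.
\end{enumerate}
The model is \emph{linked} if, in addition, every sheet $K'\neq K$ is joined to $K$ by an arc in $\Delta$ which meets $f^{-1}(K)$ only at its endpoints.
\end{defi}

The disk $K$ is itself a sheet. Every sheet has analytic boundary and is mapped onto $K$ as a branched covering, of arbitrary finite degree. The simplest model is
\begin{equation}\label{eq-initial}
f(z)=\lambda z,\qquad\Delta=D(1,\tfrac12),\qquad\varphi(z)=z.
\end{equation}

We say that a model $(\tilde f,\tilde\Delta,\tilde\varphi)$ is \emph{$\varepsilon$-close} to $(f,\Delta,\varphi)$ if $\tilde\Delta\subset\Delta$, the distance from $\tilde f$ to $f$ is less than $\varepsilon$ on $X$, and the distance from $\tilde\varphi$ to $\varphi$ is less than $\varepsilon$ on $D(0,1-\varepsilon)$. Nothing is required of $\tilde\varphi$ near the unit circle.

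\section{Backward invariant Siegel boundaries. Theorem \ref{teo:A}}\label{sect-A}

The two operations described in the introduction are the following.

\begin{prop}{\bf (Reaching a preimage)}\label{prop-reach}
Let $(f,\Delta,\varphi)$ be a linked model, let $B$ be an open set containing a point $y$ with $f(y)\in\partial K$, and let $\varepsilon>0$. Then there is an $\varepsilon$-close model $(\tilde f,\Delta,\tilde\varphi)$ such that $\tilde\varphi(\D)$ meets $B$.
\end{prop}

\begin{prop}{\bf (Shrinking the hole)}\label{prop-shrink}
Let $(f,\Delta,\varphi)$ be a model, and let $\varepsilon>0$. Then there is an $\varepsilon$-close linked model $(\tilde f,\Delta',\tilde\varphi)$ such that $\Delta'\Subset\Delta$, $\operatorname{diam}\Delta'<\varepsilon$, and $\tilde f$ has a zero in $\Delta\smallsetminus\overline{\Delta'}$.
\end{prop}

We first deduce Theorem \ref{teo:A}. The propositions are proved in Sections \ref{sect-combs}--\ref{sect-shrink}.

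\begin{proof}[Proof of Theorem \ref{teo:A}]
Let $\{B_n\}_{n\geq0}$ list a countable basis of disks for $\Ch$, each disk appearing infinitely often.

\step{1. The sequence of models.} Start with the model $(f_0,\Delta_0,\varphi_0)$ given by \eqref{eq-initial}. Given $(f_n,\Delta_n,\varphi_n)$, Proposition \ref{prop-shrink} provides a linked model $(f_n^*,\Delta_{n+1},\varphi_n^*)$, with rotation disk $K_n^*$. Call $n$ \emph{active} if $f_n^*$ maps some point of $B_n$ into $\partial K_n^*$. If $n$ is active, apply Proposition \ref{prop-reach} with $B=B_n$ to obtain $(f_{n+1},\Delta_{n+1},\varphi_{n+1})$. Otherwise, keep the linked model.

We choose the errors to be summable. Then the holes shrink to a point $z_\infty$, the functions $f_n$ and $f_n^*$ converge locally uniformly on $\Ch\smallsetminus\{z_\infty\}$ to a map $f$, and $\varphi_n$ and $\varphi_n^*$ converge locally uniformly on $\D$ to a map $\varphi$.

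Each of the following properties holds at a finite stage and is stable under small errors. Choosing all later errors small enough, we obtain that for every $n$,
\begin{enumerate}[label={(1.\arabic*)}]
\item $f$ has a zero in $\Delta_n\smallsetminus\overline{\Delta_{n+1}}$;
\item $\varphi(\D)$ meets $\Delta_n$;
\item $\varphi(\D)$ meets $B_n$, if $n$ is active.
\end{enumerate}

\step{2. The Siegel disk.} Since $\varphi(0)=0$, the map $\varphi$ is non-constant by (1.2), and hence univalent. Every compact subset of $U\coloneqq\varphi(\D)$ lies in $\varphi_n(\D)$ for large $n$, whereas $\partial\varphi_n(\D)$ meets $\Delta_n$. Hence $z_\infty\notin U$, and $f(\varphi(z))=\varphi(\lambda z)$ on $\D$. In particular, $f$ is non-constant. By (1.1), $z_\infty$ is an essential singularity. Thus $f$ is M\"obius conjugate to a transcendental meromorphic function on $\C$.

The domain $U$ lies in a Siegel disk of rotation number $\alpha$, and it is a round subdisk in the linearizing coordinate. By (1.2), it accumulates at $z_\infty\in\J(f)$. So it is not relatively compact in the Siegel disk, and must be all of it.

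\step{3. Backward invariance of $\partial U$.} Let $y\neq z_\infty$ satisfy $f(y)\in\partial U$, so that $y\in\J(f)$. Let $B\ni y$ be a disk of the basis with $z_\infty\notin\overline B$. It contains a point $y_1$ with $f(y_1)\in U$, and a repelling periodic point $y_2$ of $f$.

For large $n$, we have $f_n^*(y_1)\in K_n^*$. Moreover, $f_n^*$ has a repelling periodic point in $B$ near $y_2$, and its image cannot lie in the rotation disk $K_n^*$. Hence the connected set $f_n^*(B)$ meets $\partial K_n^*$. So every large $n$ with $B_n=B$ is active, and $U$ meets $B$ by (1.3). As $B$ can be taken arbitrarily small, $y\in\partial U$.

The set $\partial U\subset\J(f)$ is therefore closed, infinite and backward invariant. It follows that $\partial U=\J(f)$.
\end{proof}

\section{Combs and their thickening}\label{sect-combs}

\subsection{Invariant combs}

Let $K=\varphi(\overline\D)$ be a rotation disk for $f$. A \emph{comb} is a set
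\[T=K\cup\bigcup_{x\in\mathcal R}\gamma_x,\]
where $\mathcal R\subset\partial K$ is finite, and the \emph{teeth} $\gamma_x$ are disjoint smooth compact arcs. We require that $\gamma_x$ starts at its \emph{root} $x$ with a radial segment, and that $\gamma_x\cap K=\{x\}$. Its other endpoint is its \emph{tip}. For $x\in\partial K\smallsetminus\mathcal R$, we put $\gamma_x\coloneqq\{x\}$.

\begin{defi}{\bf (Invariance over a set)}\label{def-inv}
The comb $T$ is \emph{invariant over} a compact set $L$ if the following holds for all $x\in\partial K$.
\begin{itemize}
\item If $x$ and $f(x)$ are both roots, there is a diffeomorphism $\gamma_x\to\gamma_{f(x)}$ which agrees with $f$ near $x$ and near $\gamma_x\cap L$.
\item If exactly one of $x$ and $f(x)$ is a root, then $\gamma_x\cap L=\emptyset$.
\end{itemize}
\end{defi}

Suppose that $f$ embeds $\gamma_x$. By reparametrizing outside $L$, the condition at $x$ holds in each of the following situations:
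\begin{itemize}
\item $\gamma_{f(x)}=f(\gamma_x)$;
\item $\gamma_{f(x)}$ is obtained from $f(\gamma_x)$ by dropping the image of a terminal subarc of $\gamma_x$ whose closure misses $L$;
\item $\gamma_{f(x)}$ prolongs $f(\gamma_x)$, and the tip of $\gamma_x$ is not in $L$.
\end{itemize}

\begin{remark}{\bf (Wearing down a tooth)}\label{rmk-wear}
Given $\rho>1$ and a non-degenerate closed arc $I\subset\R/\Z$, define the \emph{sector}
\[\Sigma\coloneqq\{\varphi(re^{2\pi i\theta})\colon1\leq r\leq\rho,\ \theta\in I\}.\]
Cut a tooth $\gamma\subset K_\rho$ into finitely many pieces, each of angular width less than the length of $I$. Apply $f$ until all the angles of the last piece lie in the interior of $I$. This happens because $\alpha$ is irrational. Drop that piece when passing to the next image, and repeat. After finitely many steps, nothing is left.

We say that we \emph{wear down} $\gamma$ in $\Sigma$. If the resulting teeth are disjoint, Definition \ref{def-inv} holds at their roots for every $L$ which misses the dropped pieces.
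\end{remark}

To keep teeth disjoint, we place them on spirals. Given a smooth non-decreasing function $\vartheta\colon[1,\rho]\to\R$ which vanishes near $1$, define the \emph{leaves}
\begin{equation}\label{eq-leaves}
\ell_\theta(r)\coloneqq\varphi\big(re^{2\pi i(\theta+\vartheta(r))}\big),\qquad1\leq r\leq\rho,\quad\theta\in\R/\Z.
\end{equation}
They are disjoint, and $f(\ell_\theta(r))=\ell_{\theta+\alpha}(r)$.

\subsection{Thickening}

We now turn an invariant comb into a rotation disk, while keeping track of its preimages.

\begin{prop}{\bf (Thickening a comb)}\label{prop-thick}
Let $L\subset\Ch$ be a compact region bounded by finitely many disjoint smooth Jordan curves. Let $f$ be smooth and quasiregular near $L\cup K$, where $K=\varphi(\overline\D)$ is a rotation disk. Let $T$ be a comb which is invariant over $L$, and put
\[S\coloneqq\big(f^{-1}(T)\cap L\big)\smallsetminus T.\]
Assume that
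\begin{enumerate}[label={\em (\alph*)}]
\item $f$ is holomorphic near $K\cup(T\cap L)\cup\partial L$, and no critical value of $f|_L$ lies on $\partial K$ or at a tip;
\item $S\cap\partial L$ consists of finitely many non-critical points, the \emph{cut points}, each mapped to an interior point of a tooth, and $S$ meets $\partial L$ transversally at them;
\item every component of $S$ is contractible.
\end{enumerate}
Then, for every $\varepsilon>0$, there exist an open set $\Omega\supset\inte L$, a smooth quasiregular map $F\colon\Omega\to\Ch$ equal to $f$ on $\inte L$, and a $(1+\varepsilon)$-quasiconformal homeomorphism $h\colon D(0,r)\to W\subset\Omega$, with $r>1$, such that
\begin{enumerate}[label={\em (\roman*)}]
\item $F(h(z))=h(\lambda z)$, $h=\varphi$ on $D(0,1-\varepsilon)$, and $\widetilde K\coloneqq h(\overline\D)$ contains $K$ and is $\varepsilon$-close to $T$;
\item on $\Omega\smallsetminus\inte L$, the map $F$ has dilatation at most $1+\varepsilon$ and takes values in $W$;
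\item $F^{-1}(\widetilde K)$ is the disjoint union of $\widetilde K$ and of one closed Jordan domain $\varepsilon$-close to each component of $S$, and there is no critical point on their boundaries.
\end{enumerate}
\end{prop}

\begin{proof}
Near a point of $T\cap L$, the map $f$ is injective and sends $T$ onto $T$. Hence $T\cap L$ is open in $f^{-1}(T)\cap L$. So $S$ is compact and disjoint from $T$. It is a finite union of preimages of $K$ and of arcs.

\step{1. Straightening the teeth.} Let $\mathcal R_0\coloneqq\varphi^{-1}(\mathcal R)$, and let $T_0$ be the union of $\overline\D$ and the segments $\{\zeta e^t\colon0\leq t\leq1\}$, $\zeta\in\mathcal R_0$. We extend $\varphi$ to a smooth embedding $\Phi$ of a neighbourhood of $T_0$, which maps $T_0$ onto $T$, is conformal along $T_0$, and satisfies
\begin{equation}\label{eq-equiv}
f(\Phi(z))=\Phi(\lambda z)\qquad\text{near }\Phi^{-1}(T\cap L).
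\end{equation}
To do so, split $\mathcal R$ into maximal finite strings $x,f(x),f^2(x),\dots$ Parametrize the first tooth of each string by its segment, in agreement with $\varphi$ near the root. Transport this parametrization along the string by the diffeomorphisms of Definition \ref{def-inv}. Then apply Lemma \ref{lemma-arc} to the segments in order. Near the root prescribe $\varphi$, and near the points required by \eqref{eq-equiv} prescribe $z\mapsto f(\Phi(z/\lambda))$.

\step{2. The new disk.} Let $E_\delta$ and $\eta$ be as in Lemma \ref{lemma-stretch}, and put $r\coloneqq e^\eta$. Define $\mathcal E$ on $D(0,r)$ by
\[\mathcal E(\zeta e^w)\coloneqq\zeta e^{E_\delta(w)}\qquad(\zeta\in\mathcal R_0,\ |w|<\delta),\]
and as the identity elsewhere. Put $h\coloneqq\Phi\circ\mathcal E$ and $W\coloneqq h(D(0,r))$. For small $\delta$, the map $h$ is an embedding. As $\delta\to0$, its dilatation tends to $1$, and both $\widetilde K$ and $\overline W$ tend to $T$. The set $\widetilde K$ contains $K$, and it meets each tooth in an initial subarc which exhausts the tooth as $\delta\to0$.

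Define $F(h(z))\coloneqq h(\lambda z)$ on $W$. The map $\mathcal E$ commutes with the rotation, except near those $\zeta$ for which exactly one of $\zeta$ and $\lambda\zeta$ lies in $\mathcal R_0$. The corresponding sets $\gamma_x$ miss $L$. Together with \eqref{eq-equiv}, this gives the following for all $z$ in a fixed neighbourhood of $T\cap L$, if $\delta$ is small:
\begin{equation}\label{eq-local}
z\in W\iff f(z)\in W,\qquad\text{and in that case }h^{-1}(f(z))=\lambda h^{-1}(z).
\end{equation}
In particular, $F=f$ on $W\cap L$.

\step{3. Completing the preimages.} Let $c$ be a cut point. The point $f(c)$ divides $T$ into two closed parts. The germ of $S$ at $c$ is mapped into one of them; let $T_c$ be the other. We construct a smooth embedding $\Theta_c$ of a neighbourhood of $T_c$ with these properties:
\begin{itemize}
\item it is conformal along $T_c$, and near $f(c)$ it is the branch of $f^{-1}$ sending $f(c)$ to $c$;
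\item $\Theta_c(T_c)$ lies in a prescribed small disk about $c$, and meets $L$ only at $c$.
\end{itemize}
If $T_c$ is an arc, embed it as a short arc leaving $L$ at $c$, and apply Lemma \ref{lemma-arc}. Otherwise, remove from $T_c$ a short subarc ending at $f(c)$. Map the rest by a M\"obius transformation into a tiny disk outside $L$, near $c$. The image has connected complement, so the removed subarc can be embedded so as to join it smoothly to $c$. Now apply Lemma \ref{lemma-arc} to that subarc.

Take the sets $\Theta_c(T_c)$ disjoint from each other and from $T$, and put
\[\widehat S\coloneqq S\cup\bigcup_c\Theta_c(T_c).\]
The components of $\widehat S$ correspond to those of $S$, and they are still contractible. The map $f$ near $S$ and the maps $\Theta_c^{-1}$ fit together to give a quasiregular map $\hat f$ near $\widehat S$, with $\hat f^{-1}(T)=\widehat S$. As $\widehat S$ is compact, $\hat f$ restricts to a proper map from a neighbourhood $\widehat N$ of $\widehat S$ onto a neighbourhood of $T$. We take $\widehat N$ so small that it stays away from $T$, that $\hat f=f$ on $\widehat N\cap L$, and that all critical values of $\hat f$ lie in $T$. None of this depends on $\delta$.

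\step{4. Conclusion.} Put $\Omega\coloneqq\inte L\cup W\cup\hat f^{-1}(W)$. Define $F$ as $f$ on $\inte L$, as in Step 2 on $W$, and as $\hat f$ on $\hat f^{-1}(W)$. The definitions agree on overlaps. Properties (i) and (ii) hold for small $\delta$, because $\Phi$ and the $\Theta_c$ are conformal along $T_0$ and $T_c$.

A point of $L$ which is mapped into $\widetilde K$ lies in $\widehat N$ or near $T\cap L$. In the second case it lies in $\widetilde K$, by \eqref{eq-local}. Therefore
\[F^{-1}(\widetilde K)=\widetilde K\cup\hat f^{-1}(\widetilde K).\]
By (a), for small $\delta$ the critical values of $\hat f$ lie in $T\cap\inte\widetilde K$. So $\hat f^{-1}(\widetilde K)$ is a compact surface with boundary. The disk $\widetilde K$ deformation retracts onto $T\cap\widetilde K$, and the retraction lifts, since there are no critical values outside $T$. Hence $\hat f^{-1}(\widetilde K)$ deformation retracts onto $\widehat S$, with its free arcs slightly shortened. Its components are thus contractible, so they are closed Jordan domains. This proves (iii).
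\end{proof}

\section{Reaching a preimage. Proposition \ref{prop-reach}}\label{sect-reach}

If $y\in\partial K$, there is nothing to prove. So let $y\in\partial K'$, where $K'\neq K$ is a sheet, mapped onto $K$ with degree $d$. Shrinking $\Omega$, we may assume that $f$ has finitely many critical values, and that $f^{-1}(K_\rho)$ is compact for $\rho$ close to $1$. Points near $\partial K'$ inherit a radius and an angle from their images, so radial segments make sense there too.

\step{1. Choice of the spirals.} Let $\tau\subset\Delta$ be an arc linking $K$ to $K'$. We may take it smooth, radial near both ends, and free of critical values. Precomposing $\varphi$ with a rotation, which we undo at the end, we assume that $\tau$ starts at $x_0\coloneqq\varphi(1)$. Choose $\rho>1$ so close to $1$ that
\begin{enumerate}[label={(1.\arabic*)}]
\item $K_\rho\smallsetminus\inte K$ contains no critical value, so the components $K_\rho\supset K$ and $K'_\rho\supset K'$ of $f^{-1}(K_\rho)$ are disjoint closed Jordan domains;
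\item $\tau$ meets $K_\rho$ and $K_\rho'$ only in its two radial end segments;
\item the radial segment from $y$ to $\partial K'_\rho$ lies in $B$;
\item some sector $\Sigma\subset K_\rho$ lies in $\Delta$.
\end{enumerate}
Define leaves by \eqref{eq-leaves}, with $\vartheta$ equal to $d+3-\alpha$ near $\rho$. Then $\ell_\alpha$ starts at $f(x_0)$, and its last part runs along $\tau$. Fix $r_*$ with $\vartheta(r_*)=1$. Let $u>0$ be a small parameter.

\step{2. The first tooth.} The tooth $\gamma_1$, with root $f(x_0)$, follows $\ell_\alpha$ and then $\tau$ until it enters $K_\rho'$. It continues down the radial end segment of $\tau$ to a point $b$ such that $f(b)\in\ell_{2\alpha+u}$, at a radius where $d+1\leq\vartheta\leq d+2$. Such a point exists, because the leaf takes every angle in that range. From $b$, it follows the lift of $\ell_{2\alpha+u}$ downwards to the radius $r_*$. We round off the corner at $b$.

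Inside $K'_\rho$ the radius decreases along $\gamma_1$, so $\gamma_1$ is embedded. Its last part covers at least $d$ turns of the leaf, and hence winds all the way around $K'$. By (1.3), $\gamma_1$ meets $B$. For generic $u$, we can also arrange that it contains no critical value.

\step{3. The other teeth.} The tooth $\gamma_2$ is a hairpin. It follows $\ell_{2\alpha}$ up to the radius $\rho-u$, makes a smooth U-turn inside $K_\rho$ between the leaves $\ell_{2\alpha}$ and $\ell_{2\alpha+u}$, and returns along $\ell_{2\alpha+u}$ to the radius $r_*$.

The map $f$ sends the first part of $\gamma_1$ onto the outgoing strand of $\gamma_2$, and the last part onto the end of the returning strand. So there is a diffeomorphism $\gamma_1\to\gamma_2$ which agrees with $f$ outside a compact subarc $\beta\subset\Delta\smallsetminus f^{-1}(K)$. This subarc follows $\tau$, except for a short piece near $b$.

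Now wear down $\gamma_2$ in $\Sigma$, obtaining teeth $\gamma_2,\dots,\gamma_m$. As $u\to0$, the hairpin converges uniformly to a path which runs up $\ell_{2\alpha}$ and back. We choose the pieces and the times in Remark \ref{rmk-wear} for this limit path. They then work for all small $u$, so $m$ does not depend on $u$.

Inside $K_\rho$, the tooth $\gamma_j$ lies on the leaves $\ell_\theta$ with $\theta\in[j\alpha,j\alpha+u]$. For small $u$, these intervals are disjoint modulo $1$ for $0\leq j\leq m$. Hence $T\coloneqq K\cup\gamma_1\cup\dots\cup\gamma_m$ is a comb.

\step{4. Thickening.} The compact set $X\cup(f^{-1}(K)\smallsetminus K)$ misses $\Sigma\cup\beta\cup\{x_0\}$. Let $L\subset\Omega$ be a compact neighbourhood of the former set which misses the latter. Then $T$ is invariant over $L$. The teeth contain no critical value, so their preimages are disjoint smooth arcs. By Sard's theorem, we may take $\partial L$ smooth, transverse to these arcs, and disjoint from their endpoints.

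Every component of $S$ is either an arc ending at a cut point, or a sheet with some disjoint arcs attached by one end. So Proposition \ref{prop-thick} applies. Since $\partial L\subset\Delta$, every component of $S$ meets $\Delta$.

The resulting map $F$ is holomorphic on $\inte L$, and it sends the rest of its domain into $W$. So Lemma \ref{lemma-straight} applies, with $k$ as close to $1$ as we wish. Put
\[\tilde f\coloneqq\psi\circ F\circ\psi^{-1},\qquad\tilde\varphi\coloneqq\psi\circ h.\]
As the error in Proposition \ref{prop-thick} tends to $0$, the map $\psi$ tends to the identity. Since $F=f$ on the fixed neighbourhood $\inte L$ of $X$, the function $\tilde f$ is defined near $X$ and converges to $f$ there. Properties (M1)--(M3) follow from (i) and (iii), and $\tilde\varphi$ is close to $\varphi$ by (i). Finally, $\tilde\varphi(\overline\D)$ tends to $T$, which meets $B$. Hence $\tilde\varphi(\D)$ meets $B$. \hfill$\square$

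\section{Shrinking the hole. Proposition \ref{prop-shrink}}\label{sect-shrink}

\subsection{Approximation with simply connected preimages}

We need rational approximants for which the preimages of $K$ are Jordan domains, while the preimage of a slightly larger domain is connected.

\begin{lemma}{\bf (Controlled approximation)}\label{lemma-approx}
Let $Y\ni\infty$ be a continuum whose complement has finitely many components $O_1,\dots,O_s$, with $s\geq1$, and let $z_i\in O_i$. Let $K$ be a closed Jordan domain with analytic boundary and $0\in\inte K$, and let $A\supset K$ be a domain. Let $f$ be meromorphic near $Y$. Assume that $f^{-1}(K)\subset Y$ is a finite union of disjoint closed Jordan domains, with no critical point on their boundaries.

Suppose we are given finitely many arcs $\sigma$ with $f(\sigma)\subset A$, each starting at a point of $Y$ and otherwise contained in some $O_i$. Then there are rational functions $R$, converging to $f$ uniformly on a neighbourhood of $Y$, such that
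\begin{enumerate}[label={\em (\roman*)}]
\item the zeros of $R$ are the zeros of $f$ and the points $z_i$;
\item $R$ has no critical value on $\partial K$, and every component of $R^{-1}(K)$ is a closed Jordan domain;
\item the initial point of each arc $\sigma$ is joined to the corresponding $z_i$ by a path in $R^{-1}(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm-hilbert} to $\Ch\smallsetminus O_i$, in the coordinate $1/(z-z_i)$. We obtain rational functions $Q_i$, with their only pole at $z_i$, and a constant $c<1$, such that
\[D_i\coloneqq\{|Q_i|\geq c\}\]
is a closed Jordan domain in $O_i$ containing no critical point of $Q_i$ other than $z_i$. We can arrange that $f$ is defined near $Z\coloneqq\bigcap_i\{|Q_i|\leq1\}$, and that every arc $\sigma$ leaves $Z$.

Given a small $\varepsilon>0$, Theorem \ref{thm-runge} gives a rational function $u$ with $|u-1/f|<\varepsilon$ on $Z$, whose poles outside $Z$ are among the $z_i$. Define
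\[u_M\coloneqq u+\sum_{i=1}^sQ_i^M,\qquad R\coloneqq1/u_M,\]
where $M$ is large in terms of $u$. On $Z^-\coloneqq\Ch\smallsetminus\bigcup_i\inte D_i$, which is a neighbourhood of $Y$, we have $u_M-u\to0$ as $M\to\infty$. This gives the convergence, and (i) is clear.

\step{Proof of (ii).} The set $R^{-1}(K)\cap Z^-$ is a small perturbation of $f^{-1}(K)$. So it is a union of disjoint closed Jordan domains in $\inte Z^-$, with no critical point on their boundaries. Any other component of $R^{-1}(K)$ lies in some $D_i$. It contains a zero, which must be $z_i$.

On $D_i$, write $u_M=v_M+Q_i^M$. The function $v_M-u$ tends to $0$ on $D_i$, together with its derivative. At a critical point $z\in D_i\smallsetminus\{z_i\}$ of $u_M$, we have
\[M\,|Q_i(z)|^M=\left|\frac{Q_i(z)\,v_M'(z)}{Q_i'(z)}\right|\leq C\,|Q_i(z)|^k,\]
with $C,k\geq0$ independent of $M$. For large $M$, this forces $|Q_i(z)|<1$, and then $|Q_i(z)|^M\leq C/M$. So $z\in Z\cap D_i$ and $|u_M(z)-1/f(z)|<2\varepsilon$. The compact set $f(Z\cap D_i)$ misses $K$, so $R(z)\notin K$ if $\varepsilon$ is small. Hence the component containing $z_i$ is a covering of $K$ branched only at $z_i$. It is therefore a closed Jordan domain.

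\step{Proof of (iii).} Let $A^*\coloneqq\{1/w\colon w\in A\}$, a domain containing $\infty$. Let $w$ be the first point of $\sigma$ with $|Q_i(w)|=1$. For small $\varepsilon$, the function $u$ maps the part of $\sigma$ up to $w$ into $A^*$.

Choose a path $p\colon\R\to\C\smallsetminus\{0\}$, equal to $e^t$ for large $|t|$, such that $u(w)+p(t)$ stays in $A^*$, at Euclidean distance more than some $\nu>0$ from $\partial A^*$. A continuous branch of $\log p$ has bounded imaginary part. Use $\zeta\coloneqq\log(Q_i/Q_i(w))$ as a coordinate near $w$, on a square $|\re\zeta|,|\im\zeta|\leq a$ so small that $|u-u(w)|<\nu/2$ there. Write $Q_i(w)^M=e^{ib_M}$ with $0\leq b_M<2\pi$, and consider the path
\[\zeta(t)\coloneqq\frac{\log p(t)-ib_M}{M}.\]
For large $M$, it crosses the square from its left side to its right side. Along it $Q_i^M=p(t)$, so $u_M\in A^*$ there.

The right end of this path lies in the connected set $\{|Q_i|\geq e^a\}$. This set contains $z_i$, and $u_M\to\infty$ uniformly on it. The left end is joined to the initial point of $\sigma$ by going through the left half of the square and then back along $\sigma$. These joining paths can be kept in a fixed compact set on which $u\in A^*$ and all $|Q_j|<1$. So $u_M\in A^*$ along them for large $M$, which proves (iii).
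\end{proof}

\subsection{Proof of Proposition \ref{prop-shrink}}

Remove from $\Omega$ any sheets which miss $X$. Choose a point $z_1\in\Delta\smallsetminus f^{-1}(K)$. Choose round disks $\Delta''\Subset\Delta'\Subset\Delta$, centred at a point of $\partial K$, with $\operatorname{diam}\Delta'<\varepsilon$ and $z_1\notin\overline{\Delta'}$. Take $\rho>1$ so close to $1$ that $K_\rho\subset\Omega$ misses $z_1$ and the other sheets, and that some sector $\Sigma\subset K_\rho$, over an arc $I$, lies in $\Delta''$.

\step{1. A trapping region.} Choose a real trigonometric polynomial $g$ of mean zero which is positive outside the interior of $I$. As $\alpha$ is irrational, $g(\theta)=H_0(\theta+\alpha)-H_0(\theta)$ for a trigonometric polynomial $H_0$. Rescaling and adding a constant, we obtain a real-analytic function $H$ and a number $\nu>0$ with $1<H<\rho-\nu$ and
\begin{equation}\label{eq-H}
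H(\theta+\alpha)>H(\theta)+2\nu\qquad\text{for }\theta\notin\inte I.
\end{equation}
Define the Jordan domains
\[A\coloneqq\{\varphi(re^{2\pi i\theta})\colon r<H(\theta)\},\qquad A^+\coloneqq\{\varphi(re^{2\pi i\theta})\colon r<H(\theta)+\nu\}.\]
By \eqref{eq-H}, $f$ maps the closure of $A^+\smallsetminus\Sigma$ into $A$.

\step{2. Rational approximation.} Put $Y\coloneqq X\cup f^{-1}(K)\cup\overline{A^+}$. It is the union of $X$ with finitely many disjoint closed analytic Jordan domains, namely $\overline{A^+}$ and the sheets other than $K$. Each of them meets both $X$ and $\Delta$. So $Y$ is a continuum with finitely many complementary components $O_i$. Choose points $z_i\in O_i$, including the point $z_1$ above.

Whenever $O_i$ shares a boundary arc in $\Delta$ with one of these Jordan domains, choose a short arc $\sigma$ from that boundary arc into $O_i$, with $f(\sigma)\subset A$. For a sheet this is possible because $K\subset A$. For $\overline{A^+}$, we start $\sigma$ outside $\Sigma$, which is possible because $\Sigma$ is compact in $\Delta$. The radial segment from $K$ to the initial point of $\sigma$ is then also mapped into $A$.

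Let $R$ be given by Lemma \ref{lemma-approx}, and close to $f$. We claim that $R^{-1}(A)$ is connected. Every component of it contains a zero of $R$. Each sheet lies in $R^{-1}(A)$, and it is joined there to $z_i$ for each adjacent $O_i$; for $K$, we use the components adjacent to $\overline{A^+}$. Since $\Delta$ is connected, these adjacencies connect all the sheets and all the $O_i$. Hence all the zeros lie in a single component, as claimed.

The claim and property (ii) of Lemma \ref{lemma-approx} persist under small perturbations of $R$ of the same degree, and so does the existence of a zero near $z_1$. We may thus assume that the critical points of $R$ are simple and have distinct values. These values can then be moved independently. So we may also assume that the critical values in $A\smallsetminus K$ have angles in distinct orbits of the rotation by $\alpha$.

\step{3. Restoring the rotation.} The maps $f$ and $R$ are injective near $\overline{A^+}$, and the local composition $R^{-1}\circ f$ is close to the identity there. Using a cut-off function, we find a diffeomorphism $\chi$ of $\Ch$, close to the identity in $C^1$, which equals $R^{-1}\circ f$ on $A$ and the identity outside $A^+$. Put $G\coloneqq R\circ\chi$. If $R$ is close enough to $f$, then
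\begin{enumerate}[label={(3.\arabic*)}]
\item $G=f$ on $A$, and $G$ is holomorphic outside $A^+\smallsetminus A$;
\item $G(A^+\smallsetminus\Sigma)\subset A$;
\item $G^{-1}(A)$ is connected, and the components of $G^{-1}(K)$ are closed Jordan domains.
\end{enumerate}
The map $G$ has the same critical values as $R$, and its dilatation tends to $1$ as $R\to f$.

\step{4. Joining the sheets.} Fix $r_1\in(1,\min H)$, and define leaves by \eqref{eq-leaves}, with $\vartheta=1$ on $[r_1,\rho]$. Each leaf makes one full turn and is radial from the radius $r_1$ on. Let $v\in A\smallsetminus K$ be a critical value, lying on $\ell_{\theta_v}$. Choose a tooth
\[\beta_v\coloneqq\ell_{\theta_v}[1,b_v]\subset A,\qquad b_v>r_1,\]
which contains $v$ in its interior. By the choice of $R$ and of $\vartheta$, we may take the $\theta_v$ in distinct orbits of the rotation: the leaves are fixed in advance, so this is again a generic condition on the critical values.

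The comb $K\cup\bigcup_v\beta_v$ is a deformation retract of $A$, and it contains all the critical values in $A$. So its preimage under $G$ is connected, by (3.3). The preimage of $\beta_v$ consists of one cross, attached to $G^{-1}(K)$ by two of its four ends, and of arcs attached by one end.

Consider the graph whose vertices are the components of $G^{-1}(K)$ and whose edges are these crosses. It is connected. Let $\mathcal V$ be the set of critical values corresponding to a spanning tree. Then
\begin{equation}\label{eq-tree}
G^{-1}\Big(K\cup\bigcup_{v\in\mathcal V}\beta_v\Big)\quad\text{is contractible.}
\end{equation}

\step{5. Making the comb invariant.} Fix $v\in\mathcal V$, and write $\theta=\theta_v$. We add finitely many teeth on the leaves $\ell_{\theta+j\alpha}$, $j\neq0$.

In forward time, take the images of $\beta_v$ up to the first $j\geq0$ with $\theta+j\alpha\in I$. They lie in $A$, by \eqref{eq-H}. At that time the radial piece above the radius $r_1$ lies in $\Sigma$, and we drop it. Then we wear down the remainder in $\Sigma$. All these teeth lie in $A$.

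In backward time, choose $b\in(1,r_1)$ with $\ell_{\theta-\alpha}(b)\in\Sigma$, and choose $k\geq1$ with $\theta-(k+1)\alpha\in I$. Add the teeth $\ell_{\theta-j\alpha}[1,b]$ for $1\leq j\leq k$. We call
\[\ell_{\theta-\alpha}(b)\qquad\text{and}\qquad\ell_{\theta-(k+1)\alpha}(1)\]
\emph{marked points}. They lie in $\Sigma\cap A$. These are the two places where the next tooth is longer than the image of the present one.

Doing this for all $v\in\mathcal V$, we obtain a comb $T\subset A$, since distinct teeth lie on distinct leaves. The added teeth contain no critical value. By \eqref{eq-tree}, the set $G^{-1}(T)$ is contractible. So is $\mathcal G\coloneqq T\cup G^{-1}(T)$, which is obtained from it by lengthening some arcs. Since $G=f$ on $A$, the closure of $\mathcal G\smallsetminus T$ meets $T$ exactly at the marked points. Thus every component of $\mathcal G\smallsetminus T$ is contractible, and begins with an arc of a leaf issuing from a marked point.

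Surround each dropped piece and each marked point by a small smooth Jordan domain in $A\cap\Delta''$. Take these domains with disjoint closures, each meeting $\mathcal G\smallsetminus K$ only in one arc of the corresponding leaf, and with boundary transverse to it. Let $L$ be the complement of their union. Then $T$ is invariant over $L$, and the hypotheses of Proposition \ref{prop-thick} hold for $G$. Each component of $S$ has a cut point on the boundary of a domain around a marked point. A slightly larger domain in $\Delta''$ meets this component and $T$, and stays away from the other components.

\step{6. Thickening and straightening.} Let $F$, $h$ and $W$ be given by Proposition \ref{prop-thick}, and call the domain of $F$ now $\Omega_1$. If the error is small, each of the larger domains just mentioned meets $\widetilde K$ and exactly one other component of $F^{-1}(\widetilde K)$. So every such component is joined to $\widetilde K$ by an arc in $\Delta''$ which meets $F^{-1}(\widetilde K)$ only at its endpoints.

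Restrict $F$ to the open set
\[\Omega_2\coloneqq(\Omega_1\smallsetminus\Sigma)\cup F^{-1}(W),\]
which contains $\Ch\smallsetminus\Delta''$ and $F^{-1}(\widetilde K)$. As long as an orbit in $\Omega_2$ has not entered $F^{-1}(W)$, it lies in $\inte L\smallsetminus\Sigma$, where $F=G$. By (3.2), it visits $A^+\smallsetminus A$ at most once during this time. After at most one further step, it is in $W$. By (3.1), the orbit contains at most two points outside $W$ at which $\bar\partial F\neq0$.

Lemma \ref{lemma-straight} therefore applies, with $k$ as close to $1$ as we wish. Put
\[\tilde f\coloneqq\psi\circ F\circ\psi^{-1},\qquad\tilde\varphi\coloneqq\psi\circ h.\]
We take $R$ close to $f$, and then the error in Proposition \ref{prop-thick} small, so that $\psi$ is close to the identity and $\psi(\Delta'')\subset\Delta'$. Then $\tilde f$ is meromorphic near $\Ch\smallsetminus\Delta'$, and it has a zero near $z_1$. Property (M2) is given by Proposition \ref{prop-thick}(iii). The images under $\psi$ of the arcs above show that $(\tilde f,\Delta',\tilde\varphi)$ satisfies (M1) and (M3), and is linked. Finally, it is $\varepsilon$-close to $(f,\Delta,\varphi)$, because $F=G$ is close to $f$ on a fixed neighbourhood of $X$, and $h=\varphi$ away from the unit circle. \hfill$\square$

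\section{Applications. Corollaries \ref{corol:B} and \ref{corol:C}}\label{sect-appl}

Let $f$ and $U$ be as in Theorem \ref{teo:A}, and let $\varphi\colon\D\to U$ be a Riemann map with $f(\varphi(z))=\varphi(\lambda z)$. Denote by $\varphi^*(\xi)$ its radial limit at $\xi$, when it exists. The accessible points of $\partial U$ are exactly these limits (see \cite{Pom92}). For a closed arc $I\subset\partial\D$, let $\Cl(I)$ be the compact set of all limits of $\varphi(z_n)$, where $z_n$ tends to a point of $I$. Then
\begin{equation}\label{eq-cl}
f(\Cl(I)\smallsetminus\{\infty\})\subset\Cl(\lambda I).
\end{equation}
The arguments below are of the kind used by Rogers \cite{Rog92}.

\begin{lemma}{\bf (Cluster sets of arcs)}\label{lemma-cluster}
For every non-degenerate closed arc $I_0\subset\partial\D$, we have $\Cl(I_0)=\J(f)$.
\end{lemma}

\begin{proof}
Cover the circle by finitely many closed arcs shorter than $I_0$. Their cluster sets cover $\partial U=\J(f)$. So one of them, say $I$, has a cluster set with non-empty interior in $\J(f)$.

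Take a repelling periodic point in that interior, of period $k$. Take a small disk $V$ about it, with $V\cap\J(f)\subset\Cl(I)$ and $V\subset f^k(V)$. The sets $f^{kn}(V)$ increase, and by the blow-up property their union omits at most two points. There are infinitely many $n$ with $\lambda^{kn}I\subset I_0$. By \eqref{eq-cl}, $\Cl(I_0)$ contains all of $\J(f)$ except at most two points. As $\J(f)$ is perfect, the lemma follows.
\end{proof}

\begin{lemma}{\bf (Two accessible points span the Julia set)}\label{lemma-span}
Let $C\subset\J(f)$ be compact and connected, possibly a single point. If $C$ contains $\varphi^*(\xi_1)$ and $\varphi^*(\xi_2)$, with $\xi_1\neq\xi_2$, then $C=\J(f)$. In particular, $\varphi^*$ is injective.
\end{lemma}

\begin{proof}
Let $\Gamma\subset U$ be the image of the two radii ending at $\xi_1$ and $\xi_2$. It is a crosscut of the simply connected component of $\Ch\smallsetminus C$ which contains $U$. Hence the two components of $U\smallsetminus\Gamma$ lie in different components of $\Ch\smallsetminus(C\cup\Gamma)$. By Lemma \ref{lemma-cluster}, every point of $\J(f)$ lies in the closure of both. So $\J(f)\subset C\cup\Gamma$, and therefore $\J(f)=C$.
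\end{proof}

\begin{proof}[Proof of Corollary \ref{corol:B}]
The impression of the prime end $\xi$ is the intersection of the sets $\Cl(I)$, over the arcs $I$ containing $\xi$ in their interior. It equals $\J(f)$ by Lemma \ref{lemma-cluster}.

The set $\J(f)=\partial U$ is a continuum, since $U$ is simply connected. If it were the union of two proper subcontinua, each would have non-empty interior in $\J(f)$. Accessible points are dense in $\partial U$, so each would contain two of them. This contradicts Lemma \ref{lemma-span}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol:C}]
Repelling periodic points are dense in $\J(f)=\partial U$. Whenever $\varphi^*(\xi)$ exists and is finite, we have $f(\varphi^*(\xi))=\varphi^*(\lambda\xi)$. An accessible periodic point would thus give $\varphi^*(\xi)=\varphi^*(\lambda^k\xi)$ for some $k\geq1$, contradicting Lemma \ref{lemma-span}.

The measure $\omega_U$ is the push-forward of normalized Lebesgue measure under $\varphi^*$, and its support is $\partial U=\J(f)$. The Borel map $\varphi^*$ is injective, and it is defined and finite almost everywhere. So it is a measurable isomorphism between the rotation by $\alpha$ and $(\partial U,\omega_U,f)$.
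\end{proof}

\end{document}
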